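\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\ii}{\mathbf i}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\UU}{\mathbb U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\sL}{\mathsf L}
\newcommand{\sH}{\mathsf H}
\newcommand{\sE}{\mathsf E}
\newcommand{\sW}{\mathsf W}
\newcommand{\sD}{\mathsf D}
\newcommand{\sC}{\mathsf C}
\newcommand{\sM}{\mathsf M}
\newcommand{\sa}{\mathsf a}
\newcommand{\xx}{\mathsf x}
\newcommand{\pp}{\mathsf p}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Li}{Li}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
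\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Torus conformal blocks and quasi-Fuchsian manifolds]{Torus conformal blocks and the volume conjecture for quasi-Fuchsian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The one-point function of Liouville conformal field theory on the torus is an integral of a Virasoro conformal block against its complex conjugate. Giving the two factors different moduli produces the chiral amplitude that three-dimensional quantum gravity assigns to a quasi-Fuchsian manifold. We prove that at large central charge $c$ this amplitude decays like $\exp(-cV_R/12\pi)$, where $V_R$ is the renormalized volume, for every quasi-Fuchsian once-punctured torus manifold. We also prove that, for real momentum, the block with a cusp insertion exponentiates on the whole unit disk, without zeros or Stokes lines, and we identify the limit through McMullen's complex earthquakes. Both asymptotics hold up to a bounded factor. The proof combines the BPZ equation, quantum Teichm\"uller theory, ideal triangulations of convex cores, and potential theory.
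\end{abstract}
\maketitle

\section{Introduction}

Liouville conformal field theory (LCFT) quantizes the hyperbolic geometry of surfaces. It has a coupling constant $\gamma\in(0,2)$ and central charge $c=1+6Q^2$, where $Q=\frac\gamma2+\frac2\gamma$. On the torus $\CC/(\ZZ+\tau\ZZ)$ it was constructed in \cite{DRV}, and by \cite{GKRV} its one-point function of weight $\alpha\in(0,Q)$ is a constant multiple of
\begin{equation}\label{eq:boot}
\int_0^\infty C_\gamma(\alpha,Q-\ii P,Q+\ii P)\,\big|q^{\frac{P^2}2-\frac1{12}}\cF^\alpha_{\gamma,P}(q)\big|^2\,dP,\qquad q=e^{\ii\pi\tau}.
\end{equation}
Here $C_\gamma$ is the DOZZ constant and $\cF^\alpha_{\gamma,P}(q)=1+O(q^2)$ is the {\bf one-point toric conformal block}. Ghosal, Remy, Sun and Sun \cite{GRSS} wrote this block as a moment of Gaussian multiplicative chaos, as a step toward its non-perturbative properties.

Two conjectures describe these objects as $c\to\infty$. The first, due to Zamolodchikov \cite{Zam}, says that $c^{-1}\log\cF$ has a limit, governed by the Lam\'e equation. For small $q$ it was proved in \cite{DGP} from the formula of \cite{GRSS}; see \cite{GH} for formal series in higher genus. The second concerns the integral \eqref{eq:boot} with different moduli in the block and in its conjugate. By Bers' theorem, the two moduli are the conformal boundaries of a unique {\bf quasi-Fuchsian} hyperbolic $3$-manifold. The integral is the amplitude of this manifold in Virasoro TQFT, and the {\bf volume conjecture} predicts that it decays at a rate given by the renormalized volume \cite{CCHM,CEZ}. The classical side of this prediction goes back to \cite{TT}. When the moduli are equal, the manifold is Fuchsian, the path integral is positive, and probabilistic methods apply \cite{LRV}. Otherwise the predicted decay comes from exponentially fine cancellation, and one must rule out the contributions of all the non-geometric flat connections.

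In this paper we prove both conjectures globally for the torus with a cusp.

\subsection{Summary of results}
The cusp corresponds to $\alpha=Q$. Throughout the paper
\[
b=\tfrac\gamma2,\qquad \hbar=2\pi b^2,\qquad \ell=2\pi bP,\qquad F_P(\tau)=q^{\frac{P^2}2-\frac1{12}}\cF^Q_{\gamma,P}(q),
\]
so that $c/12\pi=\hbar^{-1}+O(1)$. We always assume that $b$ is below a small absolute constant. For $\tau,\tau'$ in the upper half plane $\HH$, let
\begin{equation}\label{eq:Z}
Z_\gamma(\tau,\tau')=\int_0^\infty\rho(P)F_P(\tau)\overline{F_P(\tau')}\,dP,\qquad \rho(P)=\lim_{\alpha\uparrow Q}\frac{C_\gamma(\alpha,Q-\ii P,Q+\ii P)}{Q-\alpha}.
\end{equation}
The convergence of the series and of the integral is part of our results. Let $X_\tau$ be the marked torus of modulus $\tau$, punctured at $0$. Let $M(\tau,\tau')$ be the quasi-Fuchsian manifold with conformal boundary $X_\tau\sqcup\overline{X_{\tau'}}$, and let $V_R(\tau,\tau')$ be its renormalized volume \cite{KrS,GMR,PTT}, normalized to vanish for $\tau=\tau'$.

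\begin{theorem}\label{thm:main}
Let $K\subset\HH\times\HH$ be compact. For small $\gamma$ the function $Z_\gamma$ has no zero on $K$, and uniformly on $K$,
\[
\frac{|Z_\gamma(\tau,\tau')|}{\sqrt{Z_\gamma(\tau,\tau)Z_\gamma(\tau',\tau')}}=\exp\Big(-\frac c{12\pi}V_R(\tau,\tau')+O(1)\Big)\qquad\text{as }\gamma\to0.
\]
\end{theorem}

To our knowledge, this is the first case in which the conjecture is proved on an entire quasi-Fuchsian space. The theorem includes manifolds of arbitrarily large volume, arbitrarily close to degenerate groups.

We deduce it from a result on a single block. A projective structure on $X_\tau$ with a cusp at the puncture is given by the Lam\'e equation
\begin{equation}\label{eq:lame}
\psi''(u)+\big(\tfrac14\wp(u)+E\big)\psi(u)=0,
\end{equation}
where $E\in\CC$ is the \emph{accessory parameter}. For $\ell>0$, the complex earthquake of McMullen \cite{McM} singles out a structure $\mathcal P(\ell,\tau)$ on each $X_\tau$ whose holonomy along the period $1$ has translation length $\ell$; see Appendix~\ref{app:geom}. Let $E_2=1-24q^2-\cdots$ be the Eisenstein series.

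\begin{theorem}\label{thm:block}
For every $P\ge0$ the series $\cF^Q_{\gamma,P}(q)$ converges for $|q|<1$. There is a continuous function $f(\ell,q)$ on $[0,\infty)\times\{|q|<1\}$, holomorphic in $q$, with the following property. Given $L>0$ and $r<1$, for small $\gamma$ the block has no zero with $0\le\ell\le L$ and $|q|\le r$, and uniformly in this range
\[
\log\cF^Q_{\gamma,P}(q)=\hbar^{-1}f(\ell,q)+O(1).
\]
For $\ell>0$ the accessory parameter of $\mathcal P(\ell,\tau)$ is $\frac{\pi^2}{12}E_2-\frac{\ell^2}4-\pi q\,\partial_qf$.
\end{theorem}

\subsection{Summary of method}
The proof has four steps.
\begin{enumerate}
\item[1.] We solve the Belavin--Polyakov--Zamolodchikov (BPZ) equation of \cite{GRSS} in the position of the degenerate field. This realizes the Verlinde loop operators of \cite{AGGTV,DGOT} as local operators in $\tau$, and it gives the asymptotics of the block for $|q|<\frac16$ (Section~\ref{sec:bpz}).
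\item[2.] The modular group acts unitarily on the blocks; for $\alpha<Q$ this is a case of \cite{BGKRX}. We use the loop operators to identify the action with that of quantum Teichm\"uller theory, as predicted by Teschner \cite{Tes} (Section~\ref{sec:mod}). They also show that the limiting block generates the Fenchel--Nielsen twist, as proposed in \cite{NRS} (Section~\ref{sec:cl}).
\item[3.] Suppose that $\mathcal P(\ell,\tau)$ is quasi-Fuchsian, with convex core bent along two closed geodesics. Gu\'eritaud \cite{Gue} decomposed this core into ideal tetrahedra. Each tetrahedron gives an inequality between weighted norms that gains exactly its volume, and a maximum principle accounts for the region outside the core. Together they bound the block sharply at $\tau$ (Section~\ref{sec:tet}). The use of angle structures follows the work on state integrals in \cite{AK,BGP}. The maximum principle is modeled on the envelopes of \cite{RW}.
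\item[4.] These special $\tau$ fill a dense family of arcs, so subharmonicity extends the upper bound to all $\tau$. The local equations of Step~1 turn it into a two-sided estimate. A second application of this argument gives Theorem~\ref{thm:main} (Section~\ref{sec:proof}).
\end{enumerate}
The appendices collect facts on special functions, on punctured torus groups, and from complex analysis.

\subsection{Outlook}
We do not treat conical insertions or other surfaces. The main obstacle is Step~3, which needs a geometric triangulation of the convex core built in layers. We do not know of such triangulations for general surfaces.

\section{The BPZ equation and loop operators}\label{sec:bpz}

We state the two results of this section first. Let $\nu=bP$, $\Delta=Q^2/4$ and $\UU=\{\Im\tau>\frac35\}$. Then $|q|<\frac16$ on $\UU$, and the $\mathrm{SL}_2(\ZZ)$-translates of $\UU$ cover $\HH$.

\begin{prop}\label{prop:local}
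For $|q|<\frac16$ and $|\Im\nu|<\frac18$ the block converges, and
\[
\cF^Q_{\gamma,P}(q)=e^{f_b(\ell,q)/\hbar}R_b(\ell,q),\qquad f_b(\ell,0)=0,\quad R_b(\ell,0)=1.
\]
Here $f_b,R_b$ are holomorphic, $|f_b|\le C$ and $|R_b|\le e^{C(1+|\ell|^2)}$ for an absolute constant $C$. Both converge locally uniformly as $b\to0$, and $f=\lim f_b$ is even in $\ell$. The same factorization and bounds hold for $\cF^\alpha_{\gamma,P}$ with $\alpha\in[Q-b,Q]$.
\end{prop}

For $g\in\mathrm{SL}_2(\ZZ)$ let $j_g(\tau)$ be the denominator of $g\tau$, and put $(F|g)(\tau)=j_g(\tau)^{-\Delta}F(g\tau)$ for some choice of branch. Let $\Tr_g(E,\tau)$ be the trace of the monodromy of \eqref{eq:lame} along the period $j_g(\tau)$, and write $\Tr$ when $g$ is the identity. For a holomorphic function $S(\tau)$ set
\[
\sE[S]=\ii S'+\tfrac{\pi^2}{12}E_2.
\]
The transformation law of $E_2$ gives
\begin{equation}\label{eq:Ecov}
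\sE\big[S\circ g-\tfrac\pi2\log j_g\big](\tau)=j_g(\tau)^{-2}\,\sE[S](g\tau).
\end{equation}
Thus the two functions define the same projective structure on $X_\tau\cong X_{g\tau}$.

By \eqref{eq:N}, $\rho(P)$ is a constant multiple of $N(P)^2m(P)$, where $m(P)=4\sinh(\pi bP)\sinh(\pi P/b)$ and $N$ is an explicit even function. Put
\[
G_P=N(P)F_P,\qquad A(P)=\ii\,\frac{\cosh(\pi bP+\ii\pi b^2/2)}{\sinh(\pi bP)},\qquad J\tau=-1/\tau.
\]

\begin{prop}\label{prop:loop}
There is a linear operator $\sL$ on holomorphic functions on open subsets of $\HH$, scalar or Hilbert space valued, which commutes with restriction and with constant bounded operators. Define $\sL_g$ by $\sL_g(F|g)=(\sL F)|g$. Then the following hold.
\begin{itemize}
\item[(a)] Fix $g$, $\varepsilon>0$ and a disk $D\Subset\HH$, and let $S$ range over a bounded set of holomorphic functions on a neighborhood of $\overline D$. If $r\ge\varepsilon b^2$ and $B(\tau,r)\subset D$, then at the point $\tau$
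\begin{equation}\label{eq:symbol}
\big|e^{-S/\hbar}\sL_g(e^{S/\hbar}R)-\Tr_g\cdot R-\ii\hbar\,\partial_E\!\Tr_g\cdot R'\big|\le C\Big(b^2+\frac{b^4}{r^2}\Big)\sup_{B(\tau,r)}|R|,
\end{equation}
where $\Tr_g$ and its derivative are evaluated at $(\sE[S](\tau),\tau)$.
\item[(b)] There is a constant $\zeta=\zeta(b)$ such that, on $\UU$ and for $P>0$,
\begin{equation}\label{eq:loops}
\sL G_P=2\cosh(\pi bP)\,G_P,\qquad \sL_JG_P=\zeta\big(A(P)G_{P+\ii b}+A(-P)G_{P-\ii b}\big).
\end{equation}
\end{itemize}
\end{prop}
We will see in Section~\ref{sec:mod} that $\zeta=1$.

\subsection{Construction of $\sL$ and proof of Proposition~\ref{prop:loop}(a)}
For $\alpha\in[Q-b,Q]$ let $\sigma=1+b^2-\alpha b/2$ and $\kappa=1+2\sigma(\sigma-1)/b^2$. At $\alpha=Q$ we have $\sigma=(1+b^2)/2$. The BPZ equation is
\begin{equation}\label{eq:bpz}
\big(\partial_u^2-\sigma(\sigma-1)\wp(u)+\ii\hbar\,\partial_\tau\big)\psi(u,\tau)=0.
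\end{equation}
Put $s(u)=\sin(\pi u)/\pi$, $y_1=s^\sigma$ and $y_2=s^\sigma\int_{1/2}^us^{-2\sigma}$. These functions solve $y''=(\sigma(\sigma-1)s^{-2}-\pi^2\sigma^2)y$, have Wronskian $1$, and are $\frac14$-H\"older on $[0,1]$ uniformly in $b$. So \eqref{eq:bpz} is equivalent to
\begin{equation}\label{eq:volt}
\psi(u)=h_1y_1(u)+h_2y_2(u)+\int_{u_0}^u\big(y_2(u)y_1(v)-y_1(u)y_2(v)\big)\sD\psi(v)\,dv,\qquad \sD=W-\ii\hbar\,\partial_\tau,
\end{equation}
where $u_0\in[0,1]$, the $h_i$ are holomorphic functions of $\tau$, and $W=\sigma(\sigma-1)(\wp-s^{-2})+\pi^2\sigma^2$ is bounded on $[0,1]$. The kernel is $O(|u-v|^{1/4})$. By Cauchy's estimate on $k$ nested disks, the $k$-th term of the iteration of \eqref{eq:volt} is at most
\begin{equation}\label{eq:iter}
\frac{C^{k+1}(\sup|W|+kb^2/r)^k}{\Gamma(1+5k/4)}\sup_{B(\tau,r)}(|h_1|+|h_2|).
\end{equation}
This is summable for every $r>0$. The same argument applies along complex paths. Hence solutions continue along any path avoiding the lattice, with no loss in the domain of $\tau$. Near $u=0$ they correspond bijectively to pairs $(h,\tilde h)$ of holomorphic functions, through
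\[
\psi=u^\sigma(h+\cdots)+u^{1-\sigma}(\tilde h+\cdots),
\]
where both brackets are even power series in $u$. We call $(h,\tilde h)$ the \emph{data} of $\psi$.

Let $\sC$ be the $2\times2$ matrix of operators that sends the data of $\psi(u)$ to the data of $\psi(1-u)$. Then $\sC^2=1$. Translation by $1$ through $\Im u>0$ acts on data by $\sM=\operatorname{diag}(e^{-\ii\pi\sigma},-e^{\ii\pi\sigma})\,\sC$. Therefore
\begin{equation}\label{eq:diag}
\sM+\sM^{-1}=2\cos(\pi\sigma)\operatorname{diag}(\sC_{11},-\sC_{22}).
\end{equation}
For $\alpha=Q$ we define $\sL=2\cos(\pi\sigma)\,\eta^{-\kappa}\sC_{11}\eta^\kappa$, where $\eta$ is the Dedekind function.

By \eqref{eq:Ecov} it suffices to prove \eqref{eq:symbol} for $\sL$. The coefficient $k_0$ of $(1-u)^\sigma$ in $y_2$ is $O(b^{-2})$, while $\cos\pi\sigma=O(b^2)$. Taking $u_0=0$ and $(h_1,h_2)=(h,0)$ in \eqref{eq:volt}, we find
\[
\sC_{11}h=h+\int_0^1(k_0y_1-y_2)\,\sD\psi\,dv.
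\]
So the series for $\sL$ obeys bounds of the form \eqref{eq:iter}, uniformly in $b$. Conjugation by $\eta^\kappa e^{S/\hbar}$ replaces $W$ by $W-\sE[S]+O(b^2)$. Sort the terms of the series by the number of factors $\hbar\partial_\tau$.

The terms with no such factor give the same construction for an ordinary differential equation. There $\det\sM=1$, so by \eqref{eq:diag} they sum to the trace of the monodromy times $R$. This is $(\Tr+O(b^2))R$, because $\sigma(\sigma-1)=-\frac14+O(b^4)$. In the terms with one factor, the derivative falls either on a coefficient, which gives $O(b^2)R$, or on $R$, which gives $\ii\hbar(\partial_E\!\Tr+O(b^2))R'$. The remaining terms sum to $O(b^4r^{-2})\sup|R|$. \qed

\subsection{Proofs of Propositions~\ref{prop:local} and \ref{prop:loop}(b)}
Let $z_1=e^{2\pi\ii u}$ and $z_2=e^{2\pi\ii(\tau-u)}$, so that $z_1z_2=q^2$. For $0<\Im u<\Im\tau$,
\[
\wp=-\tfrac{\pi^2}3E_2-4\pi^2V,\qquad V=\sum_{n\ge1}\frac{n(z_1^n+z_2^n)}{1-z_1^nz_2^n}.
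\]
We look for a solution of the form
\[
\Psi_P=\eta^{\kappa-1}q^{P^2/2}\exp\big(\pi\nu u+w(z_1,z_2)+b^{-2}w_0(z_1z_2)\big),
\]
where $w_0(0)=0$ and $w$ contains only monomials $z_1^kz_2^n$ with $k\ne n$. With $\partial=z_1\partial_{z_1}-z_2\partial_{z_2}$, equation \eqref{eq:bpz} reads
\[
\partial^2w-\ii\nu\,\partial w+b^2z_2\partial_{z_2}w+z_2\partial_{z_2}w_0=\sigma(\sigma-1)V-(\partial w)^2.
\]
The part with $k=n$ determines $w_0$. The rest says that $\partial w=\mathsf K[\sigma(\sigma-1)V-(\partial w)^2]$, where $\mathsf K$ kills the diagonal monomials and multiplies the others by $j/(j^2-\ii\nu j+b^2n)$, with $j=k-n$.

Use the algebra norm $\|\sum a_{kn}z_1^kz_2^n\|=\sum|a_{kn}|5^{-k-n}$. Then $\|\mathsf K\|\le\frac87$ and $\|\sigma(\sigma-1)V\|\le\frac16$, so the equation is a contraction on the ball of radius $\frac3{10}$. Its solution is holomorphic in $\nu$ and continuous up to $b=0$. We set $f_b=2\pi w_0(q^2)$. At $b=0$ this is even in $\nu$, by the symmetry $z_1\leftrightarrow z_2$.

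On $|z_1|=0.19$ the function $e^{\pi\nu u+w}$ is holomorphic for $|q|<0.19$. It solves an equation like \eqref{eq:bpz}, with $\partial_\tau=\pi\ii q\partial_q$ and an additional potential of size $O(1+|\nu|^2)$. By \eqref{eq:iter}, its coefficient $r(q)$ of $u^\sigma$ is holomorphic in the same disk, and $(2\sigma-1)|r(q)|\le e^{C(1+|\nu|^2)}$ for $|q|<\frac16$. For $\alpha=Q$ the product $(2\sigma-1)r(q)$ converges as $b\to0$. At $q=0$ the function equals
\[
\psi_\nu=e^{\pi\nu u}(1-z_1)^\sigma{}_2F_1(\sigma,\sigma-\ii\nu;1-\ii\nu;z_1).
\]
Write $\propto$ for equality up to a nonzero factor independent of $P$ and $\tau$. By Gauss's connection formula,
\[
r(0)=\frac{(-2\pi\ii)^\sigma\Gamma(1-2\sigma)}{\Gamma(1-\sigma)}\,c_+(\nu),\qquad c_+(\nu)=\frac{\Gamma(1-\ii\nu)}{\Gamma(1-\sigma-\ii\nu)},
\]
and the solution with data $(1,0)$ is $\propto c_-(\nu)\psi_\nu+c_-(-\nu)\psi_{-\nu}$, where $c_-(\nu)=\Gamma(\ii\nu)/\Gamma(\sigma+\ii\nu)$.

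Now let $P>0$ and $\alpha<Q$. By \cite[Theorems 1.1, 3.4 and 5.1]{GRSS}, the deformed block $\psi^{\alpha-b}_b$ of that paper solves \eqref{eq:bpz}, is $\eta^{\kappa-1}q^{P^2/2}$ times a power series in $q$, and is multiplied by $e^{\pi\nu}$ under $u\mapsto u+1$. Its coefficient of $u^\sigma$ is a constant multiple of $\eta^\kappa q^{P^2/2-1/12}\cF^\alpha_{\gamma,P}$. A series solution with this multiplier is unique up to a constant, because the homogeneous equation at order $q^n$ has multipliers $e^{\pm\pi b\sqrt{P^2+2n}}$. Hence
\[
\cF^\alpha_{\gamma,P}(q)=e^{f_b/\hbar}\,q^{1/12}\eta^{-1}\,r(q)/r(0).
\]
This identity of power series extends to $\alpha=Q$ by continuity and to complex $P$ by analyticity. Proposition~\ref{prop:local} follows.

Let $\alpha=Q$. Since $\sM\Psi_P=e^{\pi\nu}\Psi_P$, \eqref{eq:diag} gives the first identity in \eqref{eq:loops}. It then shows that the solution $\psi$ with data $(\eta^\kappa F_P,0)$ is a sum of eigenvectors of $\sM$ with eigenvalues $e^{\pm\pi\nu}$. By the uniqueness above,
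\[
\psi\propto c_-(\nu)\Psi_P+c_-(-\nu)\Psi_{-P}.
\]
Equation \eqref{eq:bpz} is invariant under the two substitutions
\[
\psi\mapsto e^{\ii\pi b^2(u-\tau/2)}\psi(\tau-u,\tau),\qquad \psi\mapsto\tau^{-1/2}e^{\ii\pi b^2u^2/2\tau}\psi(u/\tau,-1/\tau).
\]
The first sends $\Psi_{\ii b-P}$ to $\Psi_P$, by uniqueness of the series in $z_1,z_2$. Since $\sigma+\frac12=\frac\kappa2+\Delta$, the second shows that the coefficient of $(\tau-u)^\sigma$ in $\psi$, continued along $[0,\tau]$, is $\propto e^{\ii\pi b^2\tau/2}\eta^\kappa\sL_JF_P$. Therefore
\[
\sL_JF_P\propto c_-(\nu)\,c_+(\ii b^2-\nu)F_{P-\ii b}+(P\to-P).
\]
By \eqref{eq:Nshift} and the reflection formula for $\Gamma$,
\[
c_-(\nu)\,c_+(\ii b^2-\nu)\frac{N(P)}{N(P-\ii b)}\propto\frac{\Gamma(\ii\nu)\Gamma(1-\ii\nu)}{\Gamma(\sigma+\ii\nu)\Gamma(1-\sigma-\ii\nu)}=A(-P).
\]
This proves the second identity in \eqref{eq:loops}. \qed

\section{The action of the modular group}\label{sec:mod}

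Let $\cH=L^2(\RR_+,\frac12m(P)dP)$, and let $\sH$ be multiplication by $2\cosh(\pi bP)$. By Proposition~\ref{prop:local},
\[
\Phi(\tau)=\big(G_P(\tau)\big)_{P>0}
\]
is a holomorphic $\cH$-valued function on $\UU$. We identify $\cH$ with $L^2(\RR)$ by Theorem~\ref{thm:KFT}, so that $\sH=2\cosh(2\pi b\pp)+e^{2\pi b\xx}$. Put
\[
\sa_1=\tfrac12(\xx-\pp),\qquad\sa_2=-\tfrac12(\xx+\pp),\qquad\sa_3=\pp.
\]
These operators sum to zero, and $[\sa_j,\sa_{j+1}]=\frac1{4\pi\ii}$ for indices modulo $3$. Let $T\tau=\tau+1$ and $O\tau=-1-1/\tau$, and let $\varphi_b$ be the quantum dilogarithm.

\begin{prop}\label{prop:mod}
The function $\Phi$ extends holomorphically to $\HH$. There is a projective unitary representation $U$ of $\mathrm{PSL}_2(\ZZ)$ on $\cH$ with
\begin{equation}\label{eq:U}
\Phi|g=U_g\Phi,\qquad \sL_g\Phi=U_g^{-1}\sH U_g\Phi.
\end{equation}
Moreover $\zeta=1$, $U_T=e^{2\pi\ii\pp^2}\varphi_b(\pp-\xx)$ up to a phase, and $U_O\,\sa_j\,U_O^{-1}=\sa_{j-1}$.
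\end{prop}

\begin{proof}
We first show that the vectors $\Phi(\tau)$ span a dense subspace. Suppose that $h\ne0$ is orthogonal to all of them, and let $P_0=\inf\operatorname{supp}h$. Since $\cF=1+O(q^2)$, the Laplace transform $\int\bar hNm\,q^{P^2/2}dP$ is $O(|q|^{P_0^2/2+2})$ as $\Im\tau\to\infty$, uniformly in $\Re\tau$. By the Paley--Wiener theorem $h$ vanishes near $P_0$, a contradiction. The same argument applies to the vectors $(\sH+\ii)\Phi(\tau)$.

Under $\tau\mapsto g\tau$ the function \eqref{eq:boot} is multiplied by $|j_g|^{\alpha(Q-\alpha/2)}$ \cite{DRV,GKRV}. Let $\alpha\uparrow Q$, using Proposition~\ref{prop:local} for domination. We obtain $\|\Phi|g\|=\|\Phi\|$ on the connected set $\UU\cap g^{-1}\UU$. By polarization and density, $\Phi|g$ and $\Phi$ differ there by a constant unitary operator. The disks $g^{-1}\UU$ cover $\HH$, so $\Phi$ continues along every path, and hence to $\HH$. The first identity in \eqref{eq:U} follows, and density shows that $U$ is a projective representation. By \eqref{eq:loops}, $\sL\Phi=\sH\Phi$ on $\UU$. Pairing with vectors in the domain of $\sH$ extends this to $\HH$, which gives the second identity.

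Let $\sH_j=2\cosh(2\pi b\sa_j)+e^{2\pi b(\sa_{j+1}-\sa_{j+2})}$, so that $\sH_3=\sH$. These operators are conjugate under metaplectic transformations, so each is essentially self-adjoint on the space $\cG$ of Appendix~\ref{app:special}. We claim that $U_J^{-1}\sH U_J=\sH_1$. On functions of $p$,
\[
\sH_1\chi(p)=e^{-\pi b(p+\frac{\ii b}4)}\chi(p+\tfrac{\ii b}2)+\big(e^{\pi b(p-\frac{\ii b}4)}+e^{-3\pi b(p-\frac{\ii b}4)}\big)\chi(p-\tfrac{\ii b}2).
\]
The eigenfunctions $e_P$ of Theorem~\ref{thm:KFT} satisfy
\[
\sH_1e_P=A(P)e_{P+\ii b}+A(-P)e_{P-\ii b}.
\]
Indeed, after division by $e_P(p-\frac{\ii b}2)$, the shift equation of $S_b$ reduces this to an identity of Laurent polynomials in $e^{\pi bp}$.

For $\chi\in\cG$, raising the $p$-contour shows that $\langle e_P,\chi\rangle$ is even and entire in $P$, with at most exponential growth in horizontal strips. For $\tau\in\UU$, the function $G_P(\tau)$ is even and holomorphic for $|\Im P|\le b$, with Gaussian decay. Finally, $m(P)A(P)=m(P+\ii b)A(-P-\ii b)$ is entire. Shifting the $P$-contour and using \eqref{eq:loops}, we get
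\[
\zeta\langle\Phi(\tau),\sH_1\chi\rangle=\langle\sL_J\Phi(\tau),\chi\rangle.
\]
Hence $\zeta\ne0$, and $\zeta\sH_1$ agrees with $U_J^{-1}\sH U_J$ on the span of $\Phi(\UU)$. This span is a core for $U_J^{-1}\sH U_J$, by the density of the vectors $(\sH+\ii)\Phi(\tau)$ and analytic continuation. So the two operators are equal. Both $\sH_1$ and $\sH$ have spectrum $[2,\infty)$, which forces $\zeta=1$ and proves the claim.

We now ignore phases. The operator $U_T$ is multiplication by $e^{\ii\pi P^2/2}$, a function of $\sH_3$, and $U_{J^{-1}TJ}$ is the same function of $\sH_1$. By Theorem~\ref{thm:KFT},
\[
U_T=e^{2\pi\ii\sa_3^2}\varphi_b(-2\sa_1)=\varphi_b(2\sa_2)e^{2\pi\ii\sa_3^2},\qquad U_{J^{-1}TJ}=e^{2\pi\ii\sa_1^2}\varphi_b(-2\sa_2).
\]
Since $O=J^{-1}TJT$, the inversion formula for $\varphi_b$ gives $U_O=e^{2\pi\ii\sa_1^2}e^{4\pi\ii\sa_2^2}e^{2\pi\ii\sa_3^2}$. Conjugation by $e^{2\pi\ii\sa_j^2}$ sends $\sa_{j\pm1}$ to $\sa_{j\pm1}\pm\sa_j$, and the last assertion follows.
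\end{proof}

\section{The classical block and hyperbolic volume}\label{sec:cl}

We use the notation of Appendix~\ref{app:geom}. In particular, $t(\ell,\tau)$ is the complex twist of $\mathcal P(\ell,\tau)$, and $\lambda(\tau)$ is the hyperbolic length of the period $1$ on $X_\tau$. With $n$ as in \eqref{eq:n}, define
\[
B_P=e^{\pi QP/2}G_P,\qquad S(\ell,\tau)=\tfrac\ii4\tau\ell^2+\tfrac\pi2\ell+n(\ell)+f(\ell,q).
\]
Proposition~\ref{prop:local} says that $B_P=e^{(S+o(1))/\hbar}R_b$ on $\UU$.

\begin{prop}\label{prop:S}
The function $S$ extends continuously to $[0,\infty)\times\HH$. It is holomorphic in $\tau$ and real analytic for $\ell>0$, and $f(\ell,\cdot)$ is holomorphic for $|q|<1$. Put $E(\ell,\tau)=\sE[S(\ell,\cdot)](\tau)$.
\begin{itemize}
\item[(a)] For $\ell>0$, $E(\ell,\tau)$ is the accessory parameter of $\mathcal P(\ell,\tau)$, and $\partial_\ell S=\frac\ii2t(\ell,\tau)$.
\item[(b)] For $\ell\ge0$, we have $\Tr=2\cosh\frac\ell2$ and $\partial_E\!\Tr\ne0$ at $(E(\ell,\tau),\tau)$.
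\end{itemize}
\end{prop}

\begin{proof}
Let $\ell>0$ and take $q$ small, so that $R_b$ stays away from zero. Then $G_{P\pm\ii b}/G_P\to\mp\ii e^{\pm\ii\partial_\ell S}$ as $b\to0$. Divide \eqref{eq:loops} by $G_P$ and apply \eqref{eq:symbol} with fixed $r$. In the limit,
\begin{equation}\label{eq:traces}
\Tr(E,\tau)=2\cosh\tfrac\ell2,\qquad \Tr_J(E,\tau)=2\coth\tfrac\ell2\,\cos(\partial_\ell S).
\end{equation}
As $q\to0$ we have $E\to\frac{\pi^2}{12}-\frac{\ell^2}4$.

The accessory parameter of $\mathcal P(\ell,\tau)$ has the same limit. To see this, note that as $q\to0$ the structure contains a longer and longer cylinder in $\CC/\ZZ$ with developing map $e^{\ell z}$. The inclusion lifts to a univalent map of degree one into $\CC/\ZZ$ that avoids the lattice. Recentered at the middle of the cylinder, these maps converge to a translation. So at the middle $\wp\to-\pi^2/3$, and the Schwarzian $\frac12\wp+2E$ tends to $-\ell^2/2$.

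The function $\Tr$ is holomorphic in $(E,q)$ and equals $2\cosh\sqrt{\pi^2/12-E}$ at $q=0$. By the implicit function theorem, the two accessory parameters agree for small $q$. Integrating the geometric one in $\tau$ extends $S$ to $(0,\infty)\times\HH$, and extends $f$ to the disk.

Comparing \eqref{eq:traces} with \eqref{eq:FN}, we get $-2\ii\partial_\ell S=\pm t+2\pi\ii k$, with a constant sign and a constant integer $k$. Both $-2\ii\partial_\ell S$ and $t$ increase by $\ell$ under $\tau\mapsto\tau+1$, so the sign is $+$. On $\UU$ the function $S-\frac\pi2\ell$ is even in $\ell$, so $-2\ii\partial_\ell S\to-\ii\pi$ as $\ell\to0$. Since $-\pi<\Im t<0$ for $\ell<\lambda(\tau)$, we have $k=0$. This proves (a).

The functions $(t(\ell,\cdot)+\ii\pi)/\ell$ are univalent on $\HH$, and by evenness they converge on $\UU$ as $\ell\to0$. By Koebe's theorem they are locally bounded on $\HH$. Hence $S$ is continuous up to $\ell=0$, and $\partial_\ell E=-\frac12\partial_\tau t=O(\ell)$ locally uniformly. Differentiating \eqref{eq:traces} gives $\partial_E\!\Tr\cdot\partial_\ell E=\sinh\frac\ell2$, and (b) follows.
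\end{proof}

By (a), $\partial_\ell\Re S=-\frac12\Im t$. The function $\Im t(\cdot,\tau)$ is negative on $(0,\lambda(\tau))$ and increases from $0$ on $[\lambda(\tau),\infty)$. Therefore, whenever $\Im t(\ell_1,\tau)\ge0$,
\begin{equation}\label{eq:tangent}
\Re S(\ell,\tau)\le\Re S(\ell_1,\tau)-\tfrac12(\ell-\ell_1)\Im t(\ell_1,\tau)\qquad\text{for all }\ell\ge0.
\end{equation}
In particular $S_0(\tau):=\Re S(\lambda(\tau),\tau)=\max_\ell\Re S(\ell,\tau)$.

\begin{lemma}\label{lem:norm}
We have $S_0(g\tau)=S_0(\tau)+\frac\pi2\log|j_g(\tau)|$. As $b\to0$, $\hbar\log\|\Phi\|\le S_0+o(1)$ locally uniformly on $\HH$, and $\hbar\log\|\Phi\|\to S_0$ outside a countable set.
\end{lemma}
\begin{proof}
On $\UU$ both limits follow from Proposition~\ref{prop:local} and Laplace's method; large $\ell$ is negligible because $N\le1$ and $m\le e^{\pi QP}$. For the lower bound we exclude the countably many $q$ for which $\lim R_b(\cdot,q)$ vanishes identically. Since $\|\Phi(g\tau)\|=|j_g|^\Delta\|\Phi(\tau)\|$ and $\hbar\Delta\to\frac\pi2$, the formula for $S_0$ holds on an open set for $g=T$ and $g=J$. By analyticity it holds everywhere, for all $g$. It then transfers the limits to $\HH$.
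\end{proof}

Put $Y(\tau,\tau')=S_0(\tau)+S_0(\tau')-V_R(\tau,\tau')$. The structure $\mathcal P(\lambda(\tau),\tau)$ is Fuchsian, so $2\ii\partial_\tau S_0+\frac{\pi^2}{12}E_2=E_{\rm QF}(\tau,\tau)$. By \eqref{eq:VR},
\begin{equation}\label{eq:Y}
2\ii\,\partial_\tau Y+\tfrac{\pi^2}{12}E_2(\tau)=E_{\rm QF}(\tau,\tau').
\end{equation}
Since $Y$ is symmetric, it follows that $Y$ is the real part of a function $\mathcal Y$ holomorphic in $(\tau,\bar\tau')$.

\begin{lemma}\label{lem:vol}
Suppose that $\theta=-\Im t(\ell,\tau)>0$, and let $M(\tau,\tau')$ be the quasi-Fuchsian manifold determined by $\mathcal P(\ell,\tau)$.
\begin{itemize}
\item[(a)] We have $\Im t(\ell,\tau')=\theta$ and $\Re S(\ell,\tau)+\Re S(\ell,\tau')=Y(\tau,\tau')$.
\item[(b)] Suppose that the face of the convex core $\mathcal C$ turned toward $X_\tau$ is bent by $\theta'$ along the geodesic of slope $g^{-1}\infty$, of length $\ell'$. Then $\Im t(\ell',g\tau)=\theta'$ and
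\[
\Re S(\ell,\tau)=\Re S(\ell',g\tau)-\tfrac\pi2\log|j_g(\tau)|-\Vol(\mathcal C)+\tfrac12(\theta\ell+\theta'\ell').
\]
\end{itemize}
\end{lemma}
\begin{proof}
The projective structure at infinity is obtained by grafting the adjacent face of the convex core. So in (a) the mirror image of the structure on $\overline{X_{\tau'}}$ is $\mathcal P(\ell,\tau')$, and in (b) the structures $\mathcal P(\ell,\tau)$ and $\mathcal P(\ell',g\tau)$ coincide. This gives the values of $\Im t$.

Keep $\ell$ fixed and vary $\tau$. By \eqref{eq:Y}, the two sides of the identity in (a) have the same differential. They agree in the Fuchsian limit $\theta\to0$, so they are equal.

For (b), move along the pleating ray. In the differential of the identity, the terms in $d\tau$ cancel by \eqref{eq:Ecov}. The remaining terms on the right are
\[
-\tfrac12\theta'd\ell'-d\Vol(\mathcal C)+\tfrac12(\ell\,d\theta+\theta'd\ell'+\ell'd\theta'),
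\]
which vanish by \eqref{eq:schl}. At the Fuchsian end of the ray, $\theta$, $\theta'$ and $\Vol(\mathcal C)$ tend to $0$, and the identity becomes the formula for $S_0(g\tau)$.
\end{proof}

\section{Sharp bounds from ideal tetrahedra}\label{sec:tet}

This section proves the central estimate.

\begin{prop}\label{prop:ray}
For every $P\ge0$ the block converges for $|q|<1$. It is continuous in $(P,q)$, and $|B_P(\tau)|\le e^{C(1+\ell)/\hbar}$ locally uniformly in $\tau$. Let $\ell_1>0$, and suppose that $t(\ell_1,\tau)$ lies on a rational pleating ray. If $b\to0$ and $2\pi bP\to\ell_*$, then
\begin{equation}\label{eq:ray}
\limsup\hbar\log|B_P(\tau)|\le\Re S(\ell_1,\tau)-\tfrac12(\ell_*-\ell_1)\Im t(\ell_1,\tau).
\end{equation}
\end{prop}

\subsection{Weighted norms}
Let $\cT_0$ be the Farey triangle with vertices $0,-1,\infty$, which we label $1,2,3$. For real $\delta_1,\delta_2,\delta_3$ with sum zero, define the positive operator
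\[
\sW_\delta=\exp\frac{\delta_1\sa_2-\delta_2\sa_1}b=\exp\frac{\delta_3\xx+(\delta_2-\delta_1)\pp}{2b}.
\]
The first expression is invariant under cyclic relabeling. For a function $\delta$ with sum zero on the vertices of $\cT=g\cT_0$, put $\sW_{\cT,\delta}=U_g\sW_{\delta\circ g}U_g^{-1}$. The stabilizer of $\cT_0$ is generated by $O$, which sends vertex $j$ to vertex $j-1$. So by Proposition~\ref{prop:mod} this definition does not depend on $g$. In the next two lemmas, $C$ depends on the angles but not on $b$, provided that $b$ is small in terms of the angles.

\begin{lemma}\label{lem:flip}
If $(\cT',\delta')$ is obtained from $(\cT,\delta)$ by a tetrahedron of volume $v$, in the sense of Appendix~\ref{app:geom}, then
\[
\|\sW_{\cT',\delta'}\chi\|\le Ce^{-v/\hbar}\|\sW_{\cT,\delta}\chi\|
\]
for every $\chi$ in the domain of $\sW_{\cT,\delta}$.
\end{lemma}
\begin{proof}
By the modular action we may assume that $\cT=\cT_0$ and that the vertex $0$ is removed. Then $\cT'=T^{-1}\cT_0$ has vertices $-1,-2,\infty$, which we label $1,2,3$. In these labels $\delta_1=w$, $\delta'_2=-w$ and $\delta_3'=\delta_3+2\omega$, where the tetrahedron has angles $(\pi-w,\omega,w-\omega)$. Since $\cG$ is a core for $\sW_\delta$, we may take $\chi\in\cG$.

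Let $\mathsf z=\pp-\xx$. We have $e^{-2\pi\ii\pp^2}\xx\,e^{2\pi\ii\pp^2}=\xx-2\pp$, so $e^{-2\pi\ii\pp^2}\sW_{\delta'}e^{2\pi\ii\pp^2}=\sW_{\delta''}$ with $\delta_1''=w$ and $\delta''_3=\delta'_3$. Conjugation by $\sW_{\delta''}$ shifts $\mathsf z$ by $-\ii w/2\pi b$, which is within the strip where $\varphi_b$ is holomorphic. By \eqref{eq:tet},
\[
\|\sW_{\cT',\delta'}\chi\|=\|\sW_{\delta'}U_T\chi\|=\big\|\varphi_b\big(\mathsf z-\tfrac{\ii w}{2\pi b}\big)\sW_{\delta''}\chi\big\|\le Ce^{-v/\hbar}\|e^{\omega\mathsf z/b}\sW_{\delta''}\chi\|.
\]
On $\cG$, the operator $e^{\omega\mathsf z/b}\sW_{\delta''}$ equals $\sW_\delta$ up to a phase.
\end{proof}

\begin{lemma}\label{lem:end}
Suppose that $\delta_3>0$ and $\theta:=\max(|\delta_1|,|\delta_2|)<\pi$. For $h\in\cH$,
\begin{align}
\|\sW_\delta h\|&\le C\|(1+P)^2e^{\theta\ell/2\hbar}h\|,\label{eq:end1}\\
e^{\pi QP/2}|h(P)|&\le C(1+P)^{1/2}e^{\theta\ell/2\hbar}\|\sW_{-\delta}h\|\quad\text{for almost every }P,\label{eq:end2}
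\end{align}
whenever the right sides are finite.
\end{lemma}
\begin{proof}
As a function of $p$, $\sW_\delta e_P$ has modulus $e^{(\delta_2-\delta_1)p/2b}|e_P(p+\frac{\ii\delta_3}{4\pi b})|$. By \eqref{eq:Sb} and the identity $2\theta=\delta_3+|\delta_2-\delta_1|$, this is at most
\[
C\exp\big(-(\pi Q-\theta/b)\max(|p|,P/2)\big).
\]
So its $L^2$ norm is at most $\varpi(P)=C(1+P)^{1/2}e^{-\pi QP/2+\theta\ell/2\hbar}$. For $\chi\in\cG$, a contour shift gives $\langle e_P,\sW_\delta\chi\rangle=\langle\sW_\delta e_P,\chi\rangle$. Hence $\|\sW_\delta h\|\le\int|h|\varpi m\,dP$. Now \eqref{eq:end1} follows from the Cauchy--Schwarz inequality and $m\le e^{\pi QP}$. Inequality \eqref{eq:end2} follows by duality, since $\langle h,h'\rangle=\langle\sW_{-\delta}h,\sW_\delta h'\rangle$.
\end{proof}

\subsection{The region outside the convex core}
\begin{lemma}\label{lem:HS}
\textup{(a)} Locally uniformly in $\tau\in\HH$, we have $\|e^{2\pi\ell/\hbar}\Phi(\tau)\|\le e^{C/\hbar}$.

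\textup{(b)} If $\theta'=\Im t(\ell',\tau)>0$, then for $\theta\in[0,\pi]$,
\[
\limsup_{b\to0}\hbar\log\|(1+P)^2e^{\theta\ell/2\hbar}\Phi(\tau)\|\le\Re S(\ell',\tau)+\tfrac12\theta'\ell'+C_\tau|\theta-\theta'|.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:symbol} with $S=0$, we have $\|\sL F(\tau)\|\le C_\varepsilon\sup_{B(\tau,\varepsilon b^2)}\|F\|$. Apply this $k=\lceil4\pi/\hbar\rceil$ times. The total radius is at most $3\varepsilon$, and $\sL^k\Phi=\sH^k\Phi$ with $\sH^k\ge e^{2\pi\ell/\hbar}$. Together with Lemma~\ref{lem:norm}, this gives (a).

Fix $L\ge\lambda(\tau)$. Modulo translation, the region $\{\lambda\le L\}$ is a closed disk punctured at $q=0$. On it consider the subharmonic function
\[
\hbar\log\|\mathbf 1_{\ell\ge L}\Phi\|-\Re S(L,\cdot)+\tfrac\hbar{12}\log|q|.
\]
It is bounded above near $q=0$ by Proposition~\ref{prop:local}. On the boundary $\Re S(L,\cdot)=S_0$, so there it is at most $o(1)$ by Lemma~\ref{lem:norm}. The maximum principle gives
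\[
\hbar\log\|\mathbf 1_{\ell\ge L}\Phi(\tau)\|\le\Re S(L,\tau)+o(1).
\]
By (a), the range $\ell\ge L_0$ is negligible in (b) for some $L_0=L_0(\tau)$. On $[0,\lambda(\tau)]$ use Lemma~\ref{lem:norm}, and cut $[\lambda(\tau),L_0]$ into short intervals. The limit superior is then at most the maximum of $\Re S(L,\tau)+\frac12\theta L$ over $L\le L_0$. Now apply \eqref{eq:tangent} with $\ell_1=\ell'$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ray}}
Take a quasi-Fuchsian manifold whose convex core $\mathcal C$ is bent by $\theta$ along the slope $\infty$ and by $\theta'$ along a slope $\beta=g^{-1}\infty$. Let $(\cT_i,\delta^i)$ and $v_i$ be as in Theorem~\ref{thm:gue}, and fix a large $k$.

The triangle $\cT_k$ is a translate of $\cT_0$, and $U_T$ is multiplication by a unimodular function. Since $\delta^k(\infty)<0$, inequality \eqref{eq:end2} bounds $B_P(\tau)$ in terms of $\|\sW_{\cT_k,\delta^k}\Phi(\tau)\|$. Lemma~\ref{lem:flip}, applied $2k$ times, bounds this in terms of $\|\sW_{\cT_{-k},\delta^{-k}}\Phi(\tau)\|$. The triangle $g\cT_{-k}$ is again a translate of $\cT_0$, and $\delta^{-k}(\beta)>0$, so \eqref{eq:end1} applies to $U_g\Phi(\tau)=j_g^{-\Delta}\Phi(g\tau)$. Thus, for every $\tau\in\HH$ and almost every $P$,
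\begin{equation}\label{eq:chain}
|B_P(\tau)|\le C_k(1+P)^{1/2}\exp\Big(\frac{\theta_k\ell}{2\hbar}-\frac1\hbar\sum_{-k\le i<k}v_i\Big)|j_g(\tau)|^{-\Delta}\big\|(1+P)^2e^{\theta'_k\ell/2\hbar}\Phi(g\tau)\big\|,
\end{equation}
where $\theta_k\to\theta$ and $\theta_k'\to\theta'$ as $k\to\infty$.

First fix one such manifold and one $k$. By Lemma~\ref{lem:HS}(a), $|B_P(\tau)|\le e^{C(1+\ell)/\hbar}$ for almost every $P$, locally uniformly in $\tau$. On bounded intervals of $P$, the function $q^{1/12-P^2/2}\Phi(\tau)$ is holomorphic for $|q|<1$ with values in $L^2$. Cauchy's formula therefore bounds the Taylor coefficients of the block for almost every $P$, and by continuity for every $P$. This proves the first two assertions. It also shows that \eqref{eq:chain} holds for every $P\ge0$.

Now take the manifold determined by $\mathcal P(\ell_1,\tau)$, and let $\ell'$ be the length of $\beta$ in it. In \eqref{eq:chain} let $b\to0$ and then $k\to\infty$. By Lemma~\ref{lem:HS}(b) and $\sum v_i=\Vol(\mathcal C)$, the left side of \eqref{eq:ray} is at most
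\[
\tfrac12\theta\ell_*-\Vol(\mathcal C)-\tfrac\pi2\log|j_g(\tau)|+\Re S(\ell',g\tau)+\tfrac12\theta'\ell'.
\]
By Lemma~\ref{lem:vol}(b) this equals $\Re S(\ell_1,\tau)+\frac12\theta(\ell_*-\ell_1)$, as required. \qed

\section{Proofs of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:block}}
Convergence is in Proposition~\ref{prop:ray}, and the description of $f$ is in Proposition~\ref{prop:S}. For the uniform estimate it suffices to consider sequences with $b\to0$ and $\ell\to\ell_*\in[0,L]$. Put
\[
R(q)=\cF^Q_{\gamma,P}(q)\,e^{-f(\ell,q)/\hbar}.
\]

Let $\ell_1>0$ with $\ell_1\ge\ell_*$. The functions $\hbar\log|B_P|-\Re S(\ell_1,\cdot)$ are subharmonic and locally uniformly bounded above. By \eqref{eq:ray}, their limit superior is at most $0$ on the rational pleating rays, which we view as arcs in $\{\lambda>\ell_1\}$. These arcs are dense in that region and start on its boundary. By Lemma~\ref{lem:dense}, the bound holds locally uniformly on $\{\lambda>\ell_1\}$. Letting $\ell_1\downarrow\ell_*$, we obtain
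\[
\hbar\log|R|\le o(1)
\]
on every circle sufficiently close to $|q|=1$. By the maximum principle, this holds locally uniformly in the disk.

By Proposition~\ref{prop:local}, $R$ has no zero in a fixed disk about $0$, and $\hbar\log|R|\to0$ there. Insert $G_P$ into \eqref{eq:symbol} with $S=S(\ell,\cdot)$; note that $G_Pe^{-S/\hbar}$ is a constant multiple of $q^{-1/12}R$. By \eqref{eq:loops} and Proposition~\ref{prop:S}(b), the terms without derivative cancel, and the coefficient $\partial_E\!\Tr$ stays away from zero. Hence $R$, as a function of $\tau$, satisfies \eqref{eq:grad}.

Lemma~\ref{lem:amp} now shows that, on compact subsets of $\HH$, $R$ has no zero and $\partial_\tau\log R$ is bounded. So $\log R$ is holomorphic for $|q|\le r$, its derivative is bounded by the maximum principle, and $\log R(0)=0$. \qed

Combining this theorem with \eqref{eq:ray}, we obtain \eqref{eq:tangent} on the rational pleating rays. By density and continuity, \eqref{eq:tangent} therefore holds for all $\ell_1>0$ and $\tau\in\HH$.

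\subsection{Proof of Theorem~\ref{thm:main}}
After dropping a constant factor, $Z_\gamma(\tau,\tau')=\langle\Phi(\tau),\Phi(\tau')\rangle$. In particular \eqref{eq:Z} converges. The function $R=Z_\gamma e^{-\mathcal Y/\hbar}$ is holomorphic in $(\tau,\bar\tau')$. By Lemma~\ref{lem:norm}, $\hbar\log|R|$ is locally uniformly bounded above and tends to $0$ at some point of the diagonal.

Suppose that the face of the convex core of $M(\tau,\tau')$ turned toward $\overline{X_{\tau'}}$ is bent along a closed geodesic, of length $\ell_1$. We claim that
\begin{equation}\label{eq:upper}
\limsup_{b\to0}\hbar\log|R(\tau,\tau')|\le0.
\end{equation}
The left side is invariant under the diagonal action of the modular group, so we may assume that the geodesic has slope $\infty$. By Theorem~\ref{thm:block}, and by Lemma~\ref{lem:HS}(a) for large $\ell$,
\[
\limsup\hbar\log|Z_\gamma(\tau,\tau')|\le\sup_{\ell\ge0}\big(\Re S(\ell,\tau)+\Re S(\ell,\tau')\big).
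\]
Add the inequalities \eqref{eq:tangent} for $\tau$ and $\tau'$. By Lemma~\ref{lem:vol}(a), the linear terms cancel and the supremum equals $Y(\tau,\tau')$. This proves the claim.

For fixed $\tau'$, Lemma~\ref{lem:bers} shows that the set of such $\tau$ satisfies the hypothesis of Lemma~\ref{lem:dense}. Hence \eqref{eq:upper} holds on all of $\HH\times\HH$. By Hartogs' lemma it holds locally uniformly.

It remains to check \eqref{eq:grad}. By \eqref{eq:U} and the self-adjointness of $\sH$,
\[
\big(\sL_gZ_\gamma(\cdot,\tau')\big)(\tau)=\overline{\big(\sL_gZ_\gamma(\cdot,\tau)\big)(\tau')}.
\]
Apply \eqref{eq:symbol} to both sides. By \eqref{eq:Y}, the traces that appear are $\Tr_g(E_{\rm QF}(\tau,\tau'),\tau)$ and the conjugate of $\Tr_g(E_{\rm QF}(\tau',\tau),\tau')$. They are traces of the same element of the quasi-Fuchsian group, and their signs agree because they agree on the diagonal. So these terms cancel, and
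\[
\big|a_g\,\partial_\tau R+a_g'\,\partial_{\bar\tau'}R\big|\le C(1+b^2r^{-2})\sup_{B((\tau,\tau'),r)}|R|,
\]
where $a_g$ and $\overline{a'_g}$ are the two values of $\partial_E\!\Tr_g$. Take three elements $g$ corresponding to the vertices of a Farey triangle. The three traces embed quasi-Fuchsian space in $\CC^3$. The vectors $(a_g)$ and $(a_g')$ are nonzero tangent vectors to the two Bers slices through $M(\tau,\tau')$, so they are linearly independent by Bers' theorem. This gives \eqref{eq:grad}.

By Lemma~\ref{lem:amp}, $R$ has no zero and $\nabla\log R$ is bounded on compact sets. Thus $|R(\tau,\tau')|$, $|R(\tau,\tau)|$ and $|R(\tau',\tau')|$ have bounded ratios. The theorem follows from
\[
Y(\tau,\tau')-\tfrac12Y(\tau,\tau)-\tfrac12Y(\tau',\tau')=-V_R(\tau,\tau').\qed
\]

\appendix

\section{Conventions and facts on special functions}\label{app:special}

\subsection{The double gamma function}
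We use the double gamma function $\Gamma_b$ of \cite[Appendix A]{GRSS}. It satisfies $\Gamma_b(z+b)=\sqrt{2\pi}\,b^{bz-1/2}\Gamma_b(z)/\Gamma(bz)$. The function $S_b(z)=\Gamma_b(z)/\Gamma_b(Q-z)$ satisfies $S_b(z+b)=2\sin(\pi bz)S_b(z)$. The DOZZ formula gives
\begin{equation}\label{eq:N}
\rho(P)\propto N(P)^2m(P),\qquad N(P)\propto\frac{\Gamma_b(\frac Q2+\ii P)\Gamma_b(\frac Q2-\ii P)}{\Gamma_b(Q+\ii P)\Gamma_b(Q-\ii P)},\qquad N(0)=1.
\end{equation}
With $\sigma=(1+b^2)/2$ and $\nu=bP$, the shift equation yields
\begin{equation}\label{eq:Nshift}
\frac{N(P)}{N(P-\ii b)}\propto\frac{\Gamma(\sigma+\ii\nu)\Gamma(1-\ii\nu)}{\Gamma(1-\sigma-\ii\nu)\Gamma(1+b^2+\ii\nu)}.
\end{equation}
The integral defining $\Gamma_b$ gives
\[
\log N(P)=-2\int_0^\infty\frac{(1-\cos\nu s)(e^{-\sigma s}-e^{-2\sigma s})}{(1-e^{-b^2s})(1-e^{-s})}\frac{ds}s.
\]
So $0<N\le1$ on $\RR$, $N$ is bounded for $|\Im\nu|\le\frac18$, and locally uniformly in this strip
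\begin{equation}\label{eq:n}
\hbar\log N(P)\to n(\ell):=-4\pi\int_0^\infty\frac{1-\cos\nu s}{s^2(1+e^{s/2})}\,ds.
\end{equation}

\subsection{The quantum dilogarithm}
For $|\Im z|<Q/2$ let
\[
\varphi_b(z)=\exp\int_{\RR+\ii0}\frac{e^{2\ii zs}}{4\sinh(bs)\sinh(s/b)}\frac{ds}s.
\]
Up to constant phases, $\varphi_b(z)=e^{\ii\pi z^2/2}S_b(\frac Q2-\ii z)$ and $\varphi_b(z)\varphi_b(-z)=e^{\ii\pi z^2}$. For $w$ in a compact subset of $(0,\pi)$, uniformly in $\xi\in\RR$ (see \cite[Section 7]{BGP}),
\[
\log\big|\varphi_b\big(\tfrac{\xi-\ii w}{2\pi b}\big)\big|=-\hbar^{-1}\Im\Li_2(y)+O(1),\qquad y=e^{-\xi+\ii(\pi-w)}.
\]
Let $\omega(\xi)$ be the angle at $1$ of the triangle $(0,1,y)$. Let $v(\omega)$ be the volume of the ideal tetrahedron with angles $(\pi-w,\omega,w-\omega)$. By the Bloch--Wigner formula, $\Im\Li_2(y)=v(\omega(\xi))-\omega(\xi)\xi$. Its derivative in $\xi$ is $-\omega(\xi)$, which increases from $-w$ to $0$. So it is convex and lies above its tangent lines. For real $z$ and $0\le\omega\le w$ this gives
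\begin{equation}\label{eq:tet}
\big|\varphi_b\big(z-\tfrac{\ii w}{2\pi b}\big)\big|\le Ce^{-v(\omega)/\hbar}e^{\omega z/b}.
\end{equation}
The cases $\omega=0$ and $\omega=w$ together say that
\begin{equation}\label{eq:Sb}
\big|S_b\big(\tfrac Q2-\tfrac w{2\pi b}-\ii z\big)\big|\le Ce^{-w|z|/2b}.
\end{equation}

On $L^2(\RR,dp)$ let $\pp$ be multiplication by $p$, and let $\xx=\frac\ii{2\pi}\partial_p$. Let $\cG$ be the span of the functions $p^ke^{-ap^2+a'p}$ with $k\ge0$, $\Re a>0$ and $a'\in\CC$. This space is invariant under metaplectic transformations, and it is a core for the exponential of any real linear combination of $\xx$ and $\pp$.

\begin{theorem}[Kashaev \cite{Kas}; Faddeev--Takhtajan \cite{FT}]\label{thm:KFT}
The operator $2\cosh(2\pi b\pp)+e^{2\pi b\xx}$ is essentially self-adjoint on $\cG$. Let
\[
e_P(p)=e^{\ii\pi P^2/4}S_b(-\ii p+\tfrac{\ii P}2)S_b(-\ii p-\tfrac{\ii P}2),\qquad p\in\RR+\ii0.
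\]
The map $h\mapsto\frac12\int_0^\infty h(P)e_P\,m(P)\,dP$ is unitary from $\cH$ onto $L^2(\RR)$. It carries multiplication by $2\cosh(\pi bP)$ to this operator, and multiplication by $e^{\ii\pi P^2/2}$ to $e^{2\pi\ii\pp^2}\varphi_b(\pp-\xx)$.
\end{theorem}
The spectral variable of \cite{FT} is $P/2$, and we have inserted the phase $e^{\ii\pi P^2/4}$.

\section{Background on punctured torus groups}\label{app:geom}

The simple closed curve along the period $j_g(\tau)$ has \emph{slope} $g^{-1}\infty$.

\subsection{Complex earthquakes}
For $\ell>0$ and $t\in\CC$, consider the representation with complex Fenchel--Nielsen coordinates $(\ell,t)$ along the slope $\infty$. Up to sign, its traces along the periods $1$ and $\tau$ are
\begin{equation}\label{eq:FN}
2\cosh\tfrac\ell2\qquad\text{and}\qquad2\coth\tfrac\ell2\cosh\tfrac t2.
\end{equation}
For $\Im t\ge0$ it is the holonomy of the projective structure obtained by twisting by $\Re t$ and grafting by $\Im t$. Let $\mathcal B_\ell\subset\{-\pi<\Im t<0\}$ be the set where it is quasi-Fuchsian, with one face of the convex core bent by $-\Im t$ along the slope $\infty$. For $t\in\mathcal B_\ell$ take the projective structure at infinity on the opposite side. These structures depend analytically on $(\ell,t)$.

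\begin{theorem}[McMullen \cite{McM}]
The underlying conformal structure defines a biholomorphism from $\overline\HH\cup\mathcal B_\ell$ onto the Teichm\"uller space $\HH$. Moreover, grafting along any fixed measured lamination is a homeomorphism of Teichm\"uller space.
\end{theorem}
We write $t(\ell,\tau)$ for the inverse of this biholomorphism and $\mathcal P(\ell,\tau)$ for the projective structure. We have $t(\ell,\tau+1)=t(\ell,\tau)+\ell$, and $\Im t(\ell,\tau)$ has the sign of $\ell-\lambda(\tau)$. By the second assertion, $\Im t(\cdot,\tau)$ is injective, hence increasing, on $[\lambda(\tau),\infty)$.

For a rational slope $\beta\ne\infty$, the \emph{rational pleating ray} of $\beta$ is the set of $t\in\mathcal B_\ell$ for which the second face of the convex core $\mathcal C$ is bent along $\beta$.

\begin{theorem}[Keen--Series \cite{KS}]
Each rational pleating ray is a real analytic arc with one end on the real axis. The union of these rays is dense in $\mathcal B_\ell$.
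\end{theorem}
Along a ray, the Schl\"afli formula \cite{Bon} relates the bending angles $\theta,\theta'$ and the lengths $\ell,\ell'$ by
\begin{equation}\label{eq:schl}
d\Vol(\mathcal C)=\tfrac12(\ell\,d\theta+\ell'd\theta').
\end{equation}

\begin{lemma}\label{lem:bers}
Fix $\tau'$. The map sending $\tau$ to the bending lamination of $M(\tau,\tau')$ on the side of $\overline{X_{\tau'}}$ is a homeomorphism onto an open subset of the plane of measured laminations. In particular, near every point there is a dense family of arcs, with diameters bounded below, on which this lamination is a closed geodesic.
\end{lemma}
\begin{proof}
The map is continuous \cite{KS}. The lamination and $\tau'$ determine the metric on the face, since grafting is injective. So they determine the projective structure and its holonomy, and the map is injective. Apply invariance of domain and pull back the rays of rational slope.
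\end{proof}

\subsection{Triangulations of the convex core}
Let $\cT=\{e,e_1,e_2\}$ and $\cT'=\{e',e_1,e_2\}$ be adjacent Farey triangles, with real functions $\delta,\delta'$ of sum zero on their vertices. We say that $(\cT',\delta')$ is \emph{obtained from $(\cT,\delta)$ by a tetrahedron} if there are $\omega_1,\omega_2>0$ with $w=\omega_1+\omega_2<\pi$ such that
\[
\delta(e)=w,\qquad\delta'(e')=-w,\qquad\delta'(e_j)=\delta(e_j)+2\omega_j.
\]
The tetrahedron in question is the ideal one with dihedral angles $(\pi-w,\omega_1,\omega_2)$. It lies between two triangulated tori with pleating angles $\delta$ and $\delta'$.

\begin{theorem}[Gu\'eritaud \cite{Gue}]\label{thm:gue}
Let the convex core $\mathcal C$ of a quasi-Fuchsian punctured torus group be bent by $\theta'$ along a rational slope $\beta$ and by $\theta$ along the slope $\infty$. There is a sequence $(\cT_i,\delta^i)_{i\in\ZZ}$ in which $(\cT_{i+1},\delta^{i+1})$ is obtained from $(\cT_i,\delta^i)$ by a tetrahedron of volume $v_i$, such that $\sum v_i=\Vol(\mathcal C)$ and:
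\begin{itemize}
\item for $i\ll0$, $\beta$ is a vertex of $\cT_i$; as $i\to-\infty$, $\delta^i(\beta)$ decreases to $0$ and the other two values of $|\delta^i|$ tend to $\theta'$;
\item for $i\gg0$, $\infty$ is a vertex of $\cT_i$; as $i\to+\infty$, $\delta^i(\infty)$ increases to $0$ and the other two values of $|\delta^i|$ tend to $\theta$.
\end{itemize}
\end{theorem}
The angle relations are in \cite[Section 3]{Gue}, and rational slopes are treated in \cite[Section 9]{Gue}. The tetrahedra triangulate the interior of $\mathcal C$. At each end they form an infinite fan that spirals onto the bending geodesic. Since all angles are positive, $\delta^i(\beta)>0$ for $i\ll0$ and $\delta^i(\infty)<0$ for $i\gg0$.

\subsection{Renormalized volume}
Let $E_{\rm QF}(\tau,\tau')$ be the accessory parameter of the projective structure that $M(\tau,\tau')$ induces on $X_\tau$. It is holomorphic in $(\tau,\bar\tau')$. The function $V_R$ is symmetric and modular invariant. Its variation along a Beltrami differential $\mu$ on $X_\tau$ is $\Re\int\phi\mu$, where $\phi$ is the Schwarzian of the Bers embedding \cite{KrS,GMR,PTT}. Here $\phi=2(E_{\rm QF}(\tau,\tau')-E_{\rm QF}(\tau,\tau))$ and $\mu=\ii\,d\tau/(2\Im\tau)$, so
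\begin{equation}\label{eq:VR}
2\,\partial_\tau V_R=\ii\big(E_{\rm QF}(\tau,\tau')-E_{\rm QF}(\tau,\tau)\big).
\end{equation}

\section{Two lemmas from complex analysis}

\begin{lemma}\label{lem:dense}
Let $\Omega\subset\CC$ be open and $\mathcal A\subset\Omega$. Suppose that for each $z\in\Omega$ there is $d_0>0$ such that $\mathcal A$ contains arcs of diameter at least $d_0$ passing arbitrarily close to $z$. Let $v_n$ be subharmonic and locally uniformly bounded above, with $\limsup v_n\le0$ pointwise on $\mathcal A$. Then $v_n\le o(1)$ locally uniformly on $\Omega$.
\end{lemma}
\begin{proof}
Fix $z\notin\mathcal A$ and a disk $D\Subset\Omega$ about $z$ of radius less than $d_0/3$. Take one of the arcs, at distance $d$ from $z$. By Beurling's estimate, the harmonic measure of $\partial D$ from $z$ in the complement of the arc is $O(\sqrt d)$. Bounded convergence for $\max(v_n,0)$ on the arc gives $\limsup v_n(z)\le C\sqrt d$. Let $d\to0$ and apply Hartogs' lemma.
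\end{proof}

\begin{lemma}\label{lem:amp}
Let $R=R_b$ be holomorphic on a connected open set $\Omega\subset\CC^n$. Suppose that, as $b\to0$, $b^2\log|R|\le o(1)$ locally uniformly and $b^2\log|R(z_0)|\to0$ at one point $z_0$. Suppose also that on each compact set there are $C,r_0>0$ with
\begin{equation}\label{eq:grad}
|\nabla R(z)|\le C(1+b^2r^{-2})\sup_{B(z,r)}|R|\qquad\text{for }b^2\le r\le r_0.
\end{equation}
Then on each compact set, for small $b$, $R$ has no zero and $\nabla\log R$ is uniformly bounded.
\end{lemma}
\begin{proof}
Fix a compact set $K$, and $d>0$ such that the closed $4d$-neighborhood of $K$ lies in $\Omega$. For a large constant $\Lambda$ and a small constant $\varepsilon$, put
\[
\mu(s)=\min\big(\Lambda d^2(d-s)^{-2},\varepsilon b^{-2}\big)\quad(s<d),\qquad\mu(s)=\varepsilon b^{-2}\quad(s\ge d).
\]
Then $\Lambda\le\mu\le\varepsilon b^{-2}$ and $\mu(s+1/\mu(s))\le4\mu(s)$.

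Let $z_1\in K$ satisfy $|R(z_1)|\ge e^{-\varepsilon d/2b^2}$. Let $z$ maximize $|R(z)|\exp(-\int_0^{|z-z_1|}\mu)$ on $|z-z_1|\le3d$. For small $b$, the upper bound on $R$ forces $|z-z_1|<2d$. Suppose that $z\ne z_1$, and write $\mu=\mu(|z-z_1|)$. Maximality gives $|\nabla R(z)|\ge\mu|R(z)|$, and $|R|\le e^4|R(z)|$ on $B(z,1/\mu)$. Then \eqref{eq:grad} with $r=1/\mu$ gives
\[
\mu\le Ce^4(1+b^2\mu^2)\le Ce^4(\Lambda^{-1}+\varepsilon)\mu,
\]
which is false for suitable $\Lambda$ and $\varepsilon$. Hence $z=z_1$, and so $|\nabla R(z_1)|\le\Lambda|R(z_1)|$.

This inequality holds at every point of $K$ where $|R|\ge e^{-\varepsilon d/2b^2}$. It keeps $|R|$ comparable to $|R(z_0)|$, and so above this threshold, along any path in $K$ of bounded length from $z_0$. Enlarging $K$ to contain such paths completes the proof.
\end{proof}

\end{document}
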